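\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{corc}{Corollary C}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\bT}{\mathbf T}
\newcommand{\bfe}{\mathbf e}
\newcommand{\rH}{\mathrm H}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Be}{\mathbf B_e}
\newcommand{\BdR}{\mathbf B_{\rm dR}}
\newcommand{\DdR}{D_{\rm dR}}
\newcommand{\Dcris}{D_{\rm cris}}
\newcommand{\Drig}{D^\dagger_{\rm rig}}
\newcommand{\cyc}{\chi_{\rm cyc}}
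\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\DD}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ob}{ob}

\title[CM abelian varieties in cyclotomic towers]{The finite generation of Mordell--Weil groups of CM abelian varieties in cyclotomic towers}
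\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur conjectured that the points of an abelian variety over the cyclotomic $\Z_p$-extension of a number field form a finitely generated group. We prove this for all abelian varieties with complex multiplication, over every number field and at every prime. We show that a new point in a sufficiently high layer has vanishing $p$-adic height, and the $p$-adic analytic subgroup theorem transfers this vanishing to the N\'eron--Tate height. Non-ordinary and ramified primes are treated by means of bounded Coleman maps on finite \'etale covers of the boundary of the weight space.

\medskip

\noindent\textsc{R\'esum\'e.} Nous d\'emontrons la conjecture de Mazur sur les points des vari\'et\'es ab\'eliennes dans les $\Z_p$-extensions cyclotomiques pour toute vari\'et\'e ab\'elienne \`a multiplication complexe, tout corps de nombres et tout nombre premier. La preuve repose sur le th\'eor\`eme du sous-groupe analytique $p$-adique et sur des applications de Coleman born\'ees, d\'efinies sur des rev\^etements \'etales finis du bord de l'espace des poids.
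\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kato \cite{Kat04}, using the non-vanishing theorem of Rohrlich \cite{Roh84}, proved that the points of a modular abelian variety over $\Q(\mu_{p^\infty})$ form a finitely generated group. For CM elliptic curves over $\Q$ this had been known from \cite{Rub81} and \cite{Roh84}. In this paper we prove finite generation for every CM abelian variety over every number field, by studying first derivatives in the cyclotomic direction in place of $L$-values. Let $F$ be a number field, let $p$ be a prime and put $F_\infty=F(\mu_{p^\infty})$. The following problem goes back to Mazur \cite{Maz72}.

\begin{conj}\label{C:Mazur}
For every abelian variety $A$ over $F$, the group $A(F_\infty)$ is finitely generated.
\end{conj}

As $F$ is arbitrary, it is equivalent to ask this for the cyclotomic $\Z_p$-extension. The proofs quoted above combine an Euler system with the non-vanishing of $L(A,\chi,1)$ for almost all characters $\chi$ of $p$-power conductor. For a general $F$ neither ingredient is available, even if $A$ is a CM elliptic curve. At non-ordinary primes there is also a local difficulty. For example, the criterion of Lei and Ponsinet \cite{LP20} requires $p$ to be unramified in $F$ and certain signed Selmer groups to be cotorsion.

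We say that $A$ has complex multiplication if $\End(A_{\Qbar})\ot\Q$ contains a commutative semisimple algebra of dimension $2\dim A$. Our main result is the following.

\begin{thma}
Let $A$ be an abelian variety with complex multiplication over a number field $F$, and let $p$ be any prime. Then $A(F(\mu_{p^\infty}))$ is finitely generated.
\end{thma}

There is no hypothesis on the reduction of $A$, nor on the ramification of $p$ in $F$ or in the CM algebra, and $p=2$ is allowed. Zarhin and Parshin \cite{ZP89} asked whether Mordell's conjecture remains true over cyclotomic $\Z_p$-extensions. Theorem A gives the following cases.

\begin{corb}
Let $C$ be a smooth projective geometrically connected curve of genus at least two over $F$. If the Jacobian of $C_{\Qbar}$ has a non-zero quotient with complex multiplication, then $C(F_\infty)$ is finite. In particular, every Fermat curve of degree at least four has finitely many points over $F(\mu_{p^\infty})$, for all $F$ and $p$.
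\end{corb}

At ordinary primes Mazur also conjectured that the Selmer group over the cyclotomic $\Z_p$-extension is cotorsion. We do not prove this, since our method says nothing about Tate--Shafarevich groups. We do obtain that they are the only obstruction.

\begin{corc}
Suppose that $A$ has complex multiplication and good ordinary reduction above $p$. If the $p$-primary Tate--Shafarevich group of $A$ is finite over each layer of the cyclotomic $\Z_p$-extension of $F$, then the $p^\infty$-Selmer group of $A$ over that extension is cotorsion over the Iwasawa algebra.
\end{corc}

Our starting point is the work of Chida and Hsieh \cite{CH22} on trivial zeros of the cyclotomic Katz $p$-adic $L$-function of an imaginary quadratic field (see \cite{BH22} for CM fields). Their derivative formula involves an $\mathscr L$-invariant, which they read off from the local coordinates of a global cohomology class by the reciprocity law \cite[Lemma 4.1]{CH22}. The simplicity of the zero then becomes a transcendence question on a $2\times2$ determinant of logarithms. At the Hecke character of a CM abelian variety, zeros are expected to come from rational points, and the role of the $\mathscr L$-invariant is played by a $p$-adic height. This height turns out to be a \emph{linear} form in logarithms, so classical transcendence theory applies to it. In particular we make no use of the recently announced results on Schanuel's conjecture surveyed in \cite{Fen26}. The proof has three steps.

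\subsection*{Derivatives of cohomology classes}
Let $V$ be a one-dimensional constituent of the Tate module of $A$, and let $\Sigma$ be the set of $p$-adic embeddings $\tau$ of the base field for which $\Fil^0\DdR(V)_\tau\neq0$. To a first order cyclotomic deformation $z$ of a Selmer class we attach local derivatives $\delta(z)_\tau\in\DdR(V)_\tau$. We call $z$ \emph{admissible} if $\delta(z)_\tau=0$ for all $\tau\in\Sigma$. In Theorem \ref{T:deform} we prove that, for all but finitely many $\chi$, every Selmer class of $V\ot\chi$ has an admissible deformation. No cotorsion statement is needed here. The point is that the rank of a matrix of bounded analytic functions is locally constant outside a finite set. At ordinary primes this is the mechanism by which Schneider \cite{Sch85} and Perrin-Riou \cite{PR92} relate heights to Iwasawa modules (see also \cite{Nek06}).

\subsection*{Bounded Coleman maps}
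To obtain such a matrix at an arbitrary prime, we must cut out the Bloch--Kato conditions at all highly ramified $\chi$, to first order, by \emph{bounded} functions of $\chi$. For supersingular elliptic curves over $\Q_p$ with $a_p=0$, Kobayashi's signed Coleman maps \cite{Kob03} are of this kind. In Theorem \ref{T:Col} we construct such maps over any $p$-adic field, allowing them to take values in a finite \'etale extension of the ring of bounded functions near the boundary of the weight space. We use the observation, familiar from \cite{CC98} and \cite{Col10}, that a small element of $\Gamma$ acts on the $\psi=0$ part of a $(\varphi,\Gamma)$-module almost as a multiplication operator. Analytic interpolation of dual exponential maps at highly ramified characters was studied by Rodrigues Jacinto \cite{RJ18}. For us boundedness is the essential property.

\subsection*{Comparison of $p$-adic and N\'eron--Tate heights}
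For $P\in A(L)$ and $Q\in A^\vee(L)$ we write down in \eqref{E:height} a linear form, with algebraic coefficients, in $p$-adic logarithms of algebraic points on semi-abelian varieties. At $\tau\in\Sigma$ it uses the extension of $A$ defined by $Q$, and at $\tau\notin\Sigma$ the extension of $A^\vee$ defined by $P$. It is modelled on the height of \cite{Nek93} for the splitting of the Hodge filtration given by the complex multiplication. By the reciprocity law, it vanishes if the Kummer class of $P$ has an admissible deformation (Proposition \ref{P:recip}). By the $p$-adic analytic subgroup theorem, the corresponding component of the N\'eron--Tate pairing then vanishes too (Proposition \ref{P:transfer}). The idea of applying transcendence theory to $p$-adic heights in the presence of complex multiplication is due to Bertrand \cite{Ber84}, whose theorem covers CM elliptic curves over $\Q$. We also mention the generic non-vanishing theorem of \cite{BD20} and the use of the analytic subgroup theorem in \cite{BSW26}.

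\subsection*{Notation and convention}
We fix embeddings of $\Qbar$ into $\C$ and $\Qbar_p$. For a field $k$ of characteristic zero, put $k_n=k(\mu_{p^n})$ and $k_\infty=\bigcup k_n$. Let $\cyc$ be the $p$-adic cyclotomic character, which has Hodge--Tate weight $1$, and put
\[\ell=\log_p\circ\cyc.\]
Representations have coefficients in a finite extension $E\subset\Qbar_p$ of $\Q_p$. When a character of finite order, an embedding or a point of a rigid space is considered, we tacitly extend scalars to a finite extension over which it is defined. If $K/\Q_p$ is finite and $D$ is a $K\ot_{\Q_p}E$-module, then $D_\tau$ is its component at $\tau:K\to\Qbar_p$.

Cochains are continuous. For a $0$-cochain $b$ and a $1$-cochain $c$ we have $(\ell\cup b)(g)=\ell(g)gb$ and $(\ell\cup c)(g,g')=\ell(g)gc(g')$, so that $d(\ell\cup b)=-\ell\cup db$. Let $E[\ep]$ be the ring of dual numbers, and let $V[\ep]$ be the twist of $V\ot_EE[\ep]$ by the character $1+\ep\ell$. A \emph{deformation} of a class in $\rH^1(k,V)$ is a preimage in $\rH^1(k,V[\ep])$.

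We write $\rH^i_\Iw(k,V)$ for the Iwasawa cohomology of $k_\infty/k$, with $p$ inverted. For a number field it is taken with ramification restricted to $p$. If $\eta$ is a character of $\Gal(k_\infty/k)$ with values in $E$ or $E[\ep]$, then $h\in\rH^1_\Iw(k,V)$ has a specialization $h(\eta)\in\rH^1(k,V\ot\eta)$, and $(\gamma h)(\eta)=\eta(\gamma)^{-1}h(\eta)$. We put $\chi_\ep=\chi\cdot(1+\ep\ell)$. Thus $h(\chi_\ep)$ is a deformation of $h(\chi)$.

\section{Derivatives of local cohomology classes}

\subsection{First order deformations}
Let $K$ be a finite extension of $\Q_p$ and let $V$ be a de Rham representation of $G_K$ with $\Dcris(V)^{\varphi=1}=0$. Put $\Be=\mathbf B_{\rm cris}^{\varphi=1}$. By \cite[\S3]{BK90}, the connecting map of
\begin{equation}\label{E:fund}
0\to V\to\Be\ot V\to(\BdR/\BdR^+)\ot V\to0
\end{equation}
is an isomorphism $\exp$ from $\DdR(V)/\Fil^0$ onto
\[\rH^1_f(K,V)=\ker\bigl(\rH^1(K,V)\to\rH^1(K,\Be\ot V)\bigr).\]
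Suppose that $0\to V\to U\to E\to0$ has class $\exp(x)$, and let $e_0\in\Dcris(U)$ be the $\varphi$-invariant lift of $1$. Then
\begin{equation}\label{E:fil}
e_0+x\in\Fil^0\DdR(U).
\end{equation}
Indeed, choose $b\in\Be\ot V$ with $b-x\in\BdR^+\ot V$, and a lift $u\in U$ of $1$ with $du=db$. Then $e_0=u-b$. We shall also use the isomorphisms
\begin{equation}\label{E:Kato}
\DdR(V)\simeq\rH^1(K,\BdR\ot V),\qquad \Fil^0\DdR(V)\simeq\rH^1(K,\BdR^+\ot V)
\end{equation}
given by $x\mapsto\ell\cup x$ \cite[Chapter II, 1.2.3]{Kat93}.

\begin{defn}\label{D:delta}
Let $z\in\rH^1(K,V[\ep])$ be a deformation of a class in $\rH^1_f(K,V)$. Its image in $\rH^1(K,\Be\ot V[\ep])$ equals $\ep u$ for a class $u\in\rH^1(K,\Be\ot V)$, which is unique because $\rH^0(K,\Be\ot V)=0$. The \emph{derivative} of $z$ is the element $\delta(z)\in\DdR(V)$ such that $u=-\ell\cup\delta(z)$ in $\rH^1(K,\BdR\ot V)$.
\end{defn}

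The derivative is linear in $z$ and commutes with restriction to finite extensions of $K$.

\subsection{Crystalline $(\varphi,\Gamma)$-modules of rank one}\label{SS:phigamma}
Until the end of \S\ref{S:Col} we assume that, for some $m\geq2$,
\begin{equation}\label{E:m}
K_\infty/K\text{ is totally ramified and }\cyc:\Gamma:=\Gal(K_\infty/K)\simeq1+p^m\Z_p.
\end{equation}
This is achieved by replacing $K$ with $K_m$ for any large $m$. Let $\gamma\in\Gamma$ be the generator with $\cyc(\gamma)=1+p^m$. Let $K_{\rm ur}$ be the maximal unramified subfield of $K$, and assume that it embeds in $E$. We let $V$ be a one-dimensional crystalline $E$-representation with Hodge--Tate weights in $\{0,1\}$, such that no eigenvalue of the linearized Frobenius on $\Dcris(V)$ is a root of unity. Put
\[\Sigma(V)=\{\tau:K\to\Qbar_p\mid\Fil^0\DdR(V)_\tau\neq0\}.\]

We recall the rings of \cite{CC98} and \cite{Ber02}. The ring $\mathbf A_K^\dagger$ consists of the Laurent series over $\cO_{K_{\rm ur}}$, in a variable $Z$, which converge on some annulus $s\leq|Z|<1$. Its reduction modulo $p$ is the field of norms of $K_\infty/K$. It contains the usual element $\pi$, with $\varphi(1+\pi)=(1+\pi)^p$ and $\gamma(1+\pi)=(1+\pi)^{1+p^m}$, and we put $t=\log(1+\pi)$.

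For $r$ large, $\cR^r=\mathbf B^{\dagger,r}_{{\rm rig},K}\ot_{\Q_p}E$ is the ring of analytic functions on a rigid space $X$ over $E$. This space is a finite disjoint union of annuli $s(r)\leq|Z|<1$, each stable under $\Gamma$, and $s(r)\to1$ as $r\to\infty$. The subring $\cR^{r,b}=\mathbf B_K^{\dagger,r}\ot E$ of bounded functions is finite \'etale over the ring of bounded functions on $p^{-1/r}\leq|\pi|<1$. The ring $\cR^{pr}$ is free over $\varphi(\cR^r)$ with basis $(1+\pi)^i$, $0\leq i<p$, so the left inverse $\psi$ of $\varphi$ maps $\cR^{pr}$ to $\cR^r$. The same holds for bounded functions. Put $\cR=\bigcup_r\cR^r$. From now on $r$ is sufficiently large.

If $n\geq m$ and $p^{n-1}(p-1)\geq r$, there is a $\Gamma$-equivariant homomorphism $\iota_n:\cR^r\to(K_n\ot E)[[t]]$. Its constant term $\theta_n$ sends $1+\pi$ to a primitive $p^n$-th root of unity and satisfies
\begin{equation}\label{E:theta}
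\theta_{n+1}\circ\varphi=\theta_n,\qquad\theta_n\circ\psi=p^{-1}\Tr_{K_{n+1}/K_n}\circ\theta_{n+1}.
\end{equation}
For each $\tau:K\to\Qbar_p$ we choose an extension to $K_\infty$ and define $x_n(\tau)\in X(\Qbar_p)$ by $f(x_n(\tau))=(\tau\ot1)\theta_n(f)$. The stabilizer of this point in $\Gamma$ is $\Gal(K_\infty/K_n)$.

We need four standard facts.

\smallskip
(F1) (\cite{CC98}, \cite[\S\S3, 5]{Ber02}.) The overconvergent module of a stable lattice in $V$ is free of rank one over $\mathbf A^\dagger_K\ot_{\Z_p}\cO_E$. If $e$ is a basis, then $\Drig(V)=\cR e$. For any crystalline $U$ with Hodge--Tate weights in $\{0,1\}$ we have
\[\Drig(U)\subset N(U):=\cR\ot_{K_{\rm ur}\ot E}\Dcris(U)\subset t^{-1}\Drig(U),\]
and the completion of $\Drig(U)$ along $\iota_n$ is $\Fil^0(K_n((t))\ot_K\DdR(U))$.

\smallskip
(F2) (\cite{Liu07}, \cite[\S\S2.3, 3.1]{KPX14}.) For a $(\varphi,\Gamma)$-module $\cD$ over $\cR$ put $\rH^1(\cD)=\Ext^1(\cR,\cD)$. Then $\rH^1(\Drig(U))=\rH^1(K,U)$ for every representation $U$. There is a functorial injection
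\[\cl:\cD^{\psi=1}/(\gamma-1)\to\rH^1(\cD),\]
and the extension $\cl(y)$ contains a lift $e'$ of $1$ with $\gamma e'=e'+y$.

\smallskip
(F3) (\cite[II.1.3, III.3.2]{CC99}, \cite[\S4.4]{KPX14}.) There is a $\Gamma$-equivariant isomorphism $h\mapsto y_h$ from $\rH^1_\Iw(K,V)$ to $(\cR^{r,b}e)^{\psi=1}$. It can be normalized so that $h(\eta)=\cl(y_h\ot1)$ in $\rH^1(\Drig(V)\ot\eta)$ for all $\eta$.

\smallskip
(F4) (\cite[\S2.2]{Ber08}.) There is an exact functor $W_e$ from $(\varphi,\Gamma)$-modules to $\Be$-representations of $G_K$ such that $W_e(\cD)$ depends only on $\cD[1/t]$ and $W_e(\Drig(U))=\Be\ot U$. For $n$ large, $\BdR\ot_{\Be}W_e(\cD)$ is the base change of $\cD$ to $\BdR$ along $\iota_n$.

\smallskip
Write $N=N(V)$ and fix a basis $\bfe$ of $\Dcris(V)$ over $K_{\rm ur}\ot E$. We identify $f\bfe\in N$ with the function $f$. This identification respects the action of $\Gamma$, and it changes $\varphi$ by a locally constant unit. We extend $\iota_n$ and $\theta_n$ to $\cR^r\bfe$ by letting them act as $\varphi^{-n}$ on $\bfe$, so that \eqref{E:theta} remains true. Applying $\psi$ repeatedly shows that $N^{\psi=1}\subset\cR^r\bfe$. Finally write $e=\rho\bfe$ with $\rho\in\cR^r$. By (F1),
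\begin{equation}\label{E:rho}
\rho(x_n(\tau))\neq0\quad\text{for }\tau\in\Sigma(V).
\end{equation}

\subsection{A formula for the derivative}

\begin{lm}\label{L:deriv}
Let $\chi$ be a character of $\Gal(K_n/K)$, where $n\geq m$ and $p^{n-1}(p-1)\geq r$. Let $h\in\rH^1_\Iw(K,V)$ be such that $h(\chi)\in\rH^1_f(K,V\ot\chi)$. Then
\[y_h=(\chi(\gamma)\gamma-1)y'\quad\text{for some }y'\in N^{\psi=1}.\]
Moreover $\delta(h(\chi_\ep))_\tau=0$ for every $\tau$ such that
\begin{equation}\label{E:sum}
\sum_{0\leq i<p^{n-m}}\chi(\gamma)^i(\gamma^iy')(x_n(\tau))=0.
\end{equation}
\end{lm}

\begin{proof}
Over $K_n$, the class $h(\chi)$ defines a crystalline extension $U$ of $E$ by $V$. The push-out of $\Drig(U)$ along $\Drig(V)\to N$ is $N(U)$. It splits, because $1$ has a $\varphi$-invariant lift in $\Dcris(U)$. Since restriction to $K_n$ is injective, $h(\chi)$ vanishes in $\rH^1(N\ot\chi)$. The first assertion now follows from (F2) and (F3).

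In the $\Gamma$-coinvariants of $N^{\psi=1}\ot\chi_\ep$ we have $\gamma y'\ot1=\chi_\ep(\gamma)^{-1}(y'\ot1)$, and hence $y_h\ot1=-\ep\ell(\gamma)(y'\ot1)$. Thus the class $u$ of Definition \ref{D:delta} is obtained by applying $W_e$ to $-\ell(\gamma)\cl(y')\in\rH^1(N\ot\chi)$. By (F2) and (F4), for $n'$ large its image in $\rH^1(K,\BdR\ot V\ot\chi)$ is inflated from the cocycle
\[\Gamma\to K_{n'}[[t]]\ot_K\DdR(V)\ot\chi,\qquad\gamma\mapsto-\ell(\gamma)\iota_{n'}(y').\]
On this module $\gamma-1$ is invertible on the multiples of $t$, and it acts semisimply on the constant terms. It follows that
\[\delta(h(\chi_\ep))=p^{m-n'}\sum_{0\leq i<p^{n'-m}}\chi(\gamma)^i\gamma^i\theta_{n'}(y').\]
By \eqref{E:theta} and $\psi y'=y'$, the right-hand side is the same for all $n'\geq n$, so we may take $n'=n$. It is an eigenvector of $\Gamma$ in $K_n\ot_K\DdR(V)$. Its $\tau$-component therefore vanishes as soon as it vanishes at one extension of $\tau$ to $K_n$, and this is the condition \eqref{E:sum}.
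\end{proof}

\section{Bounded Coleman maps}\label{S:Col}

\subsection{The choice of the level}
The field of norms of $K_\infty/K$ is separable over $\mathbf F_p((\pi))$, so the reduction of $d\pi/dZ$ modulo $p$ is non-zero. Let $d$ be its $Z$-adic valuation and put $k=d+3$. Write $\gamma e=ce$ with $c\in\mathbf A_K^\dagger\ot\cO_E$. Then $\gamma\rho=c\rho$. We impose the following condition, in which bars denote reduction modulo the maximal ideal of $\cO_E$:
\begin{equation*}\label{lev}\tag{lev}
p^{m-1}\geq k+d,\qquad\ol{\gamma(Z)}\equiv Z\ \text{ and }\ \ol c\equiv1\pmod{Z^{2k+d+1}}.
\end{equation*}
Replacing $K$ with a layer $K_{m'}$ does not change $Z$, $d$ or $e$, and $\Gamma$ acts continuously on the reductions. So \eqref{lev} holds over $K_{m'}$ for all large $m'$.

Let $f$ be a Laurent series over $\cO_E$ converging on some annulus $s\leq|Z|<1$. If $\ol f$ has valuation at least $i$ (resp. exactly $i$), then $|f|\leq|Z|^i$ (resp. $|f|=|Z|^i$) when $|Z|$ is close to $1$. After increasing $r$, we thus have on $X$
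\begin{equation}\label{E:est}
|\pi|\leq|Z|,\qquad|d\pi/dZ|=|Z|^d,\qquad|\gamma(Z)-Z|,\ |c-1|\leq|Z|^{2k+d+1}.
\end{equation}
For $x\in X(\Qbar_p)$ write $|x|=|Z(x)|$, and let $\DD(x)$ be the closed disc $|Z-Z(x)|\leq|x|^k$ in the component of $x$. On this disc $|Z|=|x|$. By \eqref{E:est} it is stable under $\gamma$.

\subsection{A division lemma}

\begin{lm}\label{L:div}
Let $a$ be an integer prime to $p$ and put $u=(1+\pi)^a$. Then $u$ maps $\DD(x)$ isomorphically onto the closed disc of centre $u(x)$ and radius $|x|^{k+d}$. For $\kappa\in\{1,c\}$ there is an $E$-linear map $\mu_a^\kappa:\cR^r\to\cR^r$ with the following properties.
\begin{enumerate}
\item[(i)] It preserves $\cR^{r,b}$, and $\mu_a^\kappa(u\kappa\cdot\gamma f)=u\cdot\mu_a^\kappa(f)$.
\item[(ii)] $\mu_a^1(\rho f)=\mu_a^1(\rho)\,\mu_a^c(f)$.
\item[(iii)] Let $\lambda$ be a linear form on $\cO(\DD(x))$ such that $\lambda(u\kappa\cdot\gamma g)=u(x)\lambda(g)$ for all $g$. Then $\lambda(f)=\lambda(1)\cdot\mu_a^\kappa(f)(x)$ for all $f\in\cR^r$. If $\lambda\neq0$, then $\lambda(1)\neq0$.
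\end{enumerate}
\end{lm}

\begin{proof}
Let $Y$ be a closed annulus $s(r)\leq|Z|\leq s<1$ in a component of $X$, and let $\cA=\cO(Y)$ with the supremum norm. The space of pairs $(x,y)$ with $x\in Y$ and $y\in\DD(x)$ has ring of functions $\cA\langle w\rangle$, where $Z(y)=Z(x)+Z(x)^kw$. For $f\in\cR^r$, let $f^\sharp\in\cA\langle w\rangle$ be the function $(x,y)\mapsto f(y)$. Let $\gamma$ act $\cA$-linearly on $\cA\langle w\rangle$ through the variable $y$, so that $\gamma(f^\sharp)=(\gamma f)^\sharp$. Consider the $\cA$-linear operator
\[\Theta^\kappa=(u\kappa)^\sharp\gamma-u=(u^\sharp-u)+u^\sharp(\kappa^\sharp\gamma-1),\]
where $u$ without $\sharp$ is regarded as an element of $\cA$.

We estimate the two terms on the fibre over $x$. Put $u'=du/dZ$. Then $|u|=1$ and $|u'|=|Z|^d$ on $X$. By Cauchy's inequalities,
\[|u^\sharp-u-u'Z^kw|\leq|x|^{2(k-1)}=|x|^{k+d+1}.\]
This proves the first assertion. By \eqref{E:est}, $\gamma$ changes $w$ by a function of norm at most $|x|^{k+d+1}$. Hence $\gamma-1$ and $\kappa^\sharp\gamma-1$ have operator norm at most $|x|^{k+d+1}$ on the fibre. We conclude that
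\[\Theta^\kappa=u'Z^k\cdot(w+B),\]
where $u'Z^k\in\cA^\times$ and $B$ is an $\cA$-linear operator of norm at most $s<1$.

The map $(f_0,g)\mapsto f_0+wg$ is an isometric isomorphism $\cA\oplus\cA\langle w\rangle\to\cA\langle w\rangle$. So is its perturbation $(f_0,g)\mapsto f_0+(w+B)g$. Therefore
\begin{equation}\label{E:div}
\cA\langle w\rangle=\cA\oplus\Theta^\kappa\cA\langle w\rangle,
\end{equation}
and the projection to $\cA$ has norm one. Define $\mu_a^\kappa(f)|_Y$ to be the projection of $f^\sharp$. By the uniqueness in \eqref{E:div}, these functions glue as $Y$ varies. They satisfy $\sup_Y|\mu_a^\kappa(f)|\leq\sup_Y|f|$, so bounded functions are sent to bounded functions. The identity in (i) holds because the projection is $\cA$-linear and kills $\Theta^\kappa f^\sharp$.

For (ii), multiply the equation $f^\sharp=\mu_a^c(f)+\Theta^cg$ by $\rho^\sharp$ and use $\rho^\sharp\Theta^cg=\Theta^1(\rho^\sharp g)$. For (iii), specialize \eqref{E:div} at $x$. Every element of $\cO(\DD(x))$ is then a constant plus an element of the image of $u\kappa\gamma-u(x)$, and for $f\in\cR^r$ we may take the constant to be $\mu_a^\kappa(f)(x)$.
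\end{proof}

\subsection{Twisted sums}
Every $y\in\cR^r\bfe$ can be written in $N$ as
\[y=\sum_{0\leq a<p^m}(1+\pi)^a\varphi^m(y_a),\qquad y_a=\psi^m((1+\pi)^{-a}y)\in\cR^r\bfe.\]
If $y\in\cR^{r,b}e$, then $y_a\in\cR^{r,b}e$. Since $\cyc(\gamma)=1+p^m$, we have
\begin{equation}\label{E:Ua}
(\gamma y)_a=U_ay_a,\quad\text{where }U_a=(1+\pi)^a\gamma.
\end{equation}
The next lemma shows that the sum in \eqref{E:sum} depends on only one of the $y_a$, and only on its restriction to one disc.

\begin{lm}\label{L:sum}
Let $\chi$ be a character of $\Gamma$ of order $p^j$, where $j\geq m$ and $p^{j-1}(p-1)\geq r$. Let $\tau\in\Sigma(V)$. There exist an integer $0<a<p^m$ prime to $p$, a point $x\in X(\Qbar_p)$ with $(1+\pi(x))^a=\chi(\gamma)^{-1}$, and a linear form $\lambda$ on $\cO(\DD(x))$ such that
\begin{enumerate}
\item[(i)] $\lambda\circ U_a=\chi(\gamma)^{-1}\lambda$;
\item[(ii)] $\lambda$ is non-zero on $\rho\,\cO(\DD(x))$;
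\item[(iii)] for some $C\neq0$ and all $y\in\cR^r\bfe$,
\[\sum_{0\leq i<p^j}\chi(\gamma)^i(\gamma^iy)(x_{j+m}(\tau))=C\lambda(y_a).\]
\end{enumerate}
\end{lm}

\begin{proof}
Write $x_j=x_j(\tau)$ and $\xi=1+\pi(x_j)$. Then $\xi$ is a primitive $p^j$-th root of unity, so $\chi(\gamma)^{-1}=\xi^{a_0}$ with $p\nmid a_0$. By \eqref{E:theta} and \eqref{E:Ua}, the sum in (iii) equals
\begin{equation}\label{E:double}
\sum_{0\leq a<p^m}C_a\sum_{0\leq i<p^j}\chi(\gamma)^i(U_a^iy_a)(x_j),
\end{equation}
with non-zero constants $C_a$ independent of $y$.

Put $J=p^{j-m}$ and write $(1+p^m)^J=1+p^mJv$. The binomial theorem gives $v\equiv1\pmod{p^{m-1}}$. We have $U_a^J=(1+\pi)^{aJv}\gamma^J$, and $\gamma^J$ fixes $x_j$. Hence, for any function $g$,
\begin{equation}\label{E:period}
\chi(\gamma)^J(U_a^Jg)(x_j)=\xi^{J(av-a_0)}g(x_j).
\end{equation}
As $\xi^J$ is a primitive $p^m$-th root of unity, the inner sum in \eqref{E:double} vanishes unless $av\equiv a_0\pmod{p^m}$. This congruence determines $a$, which is prime to $p$. For this $a$ the inner sum is $p^m\lambda(y_a)$, where
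\[\lambda(g)=\sum_{0\leq i<J}\chi(\gamma)^i(U_a^ig)(x_j),\qquad g\in\cO(\DD(x_j)).\]
This proves (iii), and (i) follows from \eqref{E:period}. The form $\lambda$ is a combination, with non-zero coefficients, of the evaluations at the $J$ distinct points of the orbit of $x_j$. So (ii) follows from \eqref{E:rho}.

It remains to find $x$. Since $a\equiv a_0\pmod{p^{m-1}}$, we deduce from \eqref{lev} and \eqref{E:est} that
\[|\xi^{a_0}-\xi^a|\leq|\xi-1|^{p^{m-1}}\leq|x_j|^{k+d}.\]
By Lemma \ref{L:div} there is $x\in\DD(x_j)$ with $(1+\pi(x))^a=\xi^{a_0}$, and then $\DD(x)=\DD(x_j)$.
\end{proof}

\subsection{The Coleman map}
Let $\Lambda^r$ be the ring of bounded analytic functions over $E$ on the annulus $p^{-1/r}\leq|T|<1$. It is a domain. Since $E$ is discretely valued, a non-zero element of $\Lambda^r$ has finitely many zeros.

\begin{thm}\label{T:Col}
Let $V$ be as in \S\ref{SS:phigamma}, and assume \eqref{E:m} and \eqref{lev}. For every large $r$ there exist a finite \'etale $\Lambda^r$-algebra $\cS$ and an $E$-linear map
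\[\Col:\rH^1_\Iw(K,V)\to\cS,\qquad\Col(\gamma h)=(1+T)\Col(h),\]
with the following property. Let $\chi$ be a character of $\Gamma$ of sufficiently large finite order, and let $\tau\in\Sigma(V)$. Then there is a $\Qbar_p$-point $x=x(\chi,\tau)$ of $\cS$, lying over $T=\chi(\gamma)^{-1}-1$, such that for every $h\in\rH^1_\Iw(K,V)\ot_E\Qbar_p$ with $h(\chi)\in\rH^1_f(K,V\ot\chi)$:
\begin{enumerate}
\item[(i)] $\Col(h)$ vanishes at $x$;
\item[(ii)] if $\Col(h)$ vanishes to order at least two at $x$, then $\delta(h(\chi_\ep))_\tau=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cS$ be the product of copies of $\cR^{r,b}$ indexed by the integers $0<a<p^m$ prime to $p$, with $T$ acting on the $a$-th factor as $(1+\pi)^a-1$. It is finite \'etale over $\Lambda^r$, because $\pi\mapsto(1+\pi)^a-1$ is an automorphism of the annulus $p^{-1/r}\leq|\pi|<1$. Writing $y=y_h$, we have $y_a/\rho\in\cR^{r,b}$, and we define
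\[\Col(h)=\bigl(\mu_a^c(y_a/\rho)\bigr)_a.\]
By Lemma \ref{L:div}(i) and \eqref{E:Ua}, this lies in $\cS$ and $\Col(\gamma h)=(1+T)\Col(h)$.

Given $\chi$ and $\tau$, let $a$, $x$ and $\lambda$ be as in Lemma \ref{L:sum}, and regard $x$ as a point of the $a$-th factor of $\cS$. Let $y'$ be as in Lemma \ref{L:deriv}. Then
\[y_a=(\chi(\gamma)U_a-1)y'_a,\]
so $\lambda(y_a)=0$. The form $g\mapsto\lambda(\rho g)$ is non-zero and satisfies the hypothesis of Lemma \ref{L:div}(iii) with $\kappa=c$. Hence $\mu_a^c(y_a/\rho)(x)=0$, which is (i).

By Lemma \ref{L:div}(i) and (ii), we have an identity of analytic functions on $X$:
\[\mu_a^1(\rho)\cdot\mu_a^c(y_a/\rho)=\mu_a^1(y_a)=\bigl(\chi(\gamma)(1+\pi)^a-1\bigr)\cdot\mu_a^1(y'_a).\]
The first factor on the right has a simple zero at $x$. Under the hypothesis of (ii) we get $\mu_a^1(y'_a)(x)=0$, and then $\lambda(y'_a)=0$ by Lemma \ref{L:div}(iii) with $\kappa=1$. By Lemma \ref{L:sum}(iii), the condition \eqref{E:sum} holds, and (ii) follows from Lemma \ref{L:deriv}.
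\end{proof}

\section{Galois cohomology classes and $p$-adic heights}

\subsection{One-motives with complex multiplication}\label{SS:motive}
Let $\cK$ be a CM field with ring of integers $\cO$. Let $A$ be an abelian variety of dimension $[\cK:\Q]/2$ over a number field $L$, with an action of $\cO$ and with good reduction everywhere. We let $\alpha\in\cO$ act on $A^\vee$ by the dual endomorphism.

Fix $\sigma:\cK\to\Qbar$. For a $\cK\ot\Q_p$-module $Y$ put $Y_\sigma=Y\ot_{\cK\ot\Q_p,\sigma}E$. The representation $V=V_\sigma:=(V_pA)_\sigma$ is one-dimensional. It is unramified outside $p$ and crystalline above $p$, with Hodge--Tate weights in $\{0,1\}$. At every finite place its Frobenius eigenvalues are Weil numbers of weight $-1$. Put
\[\Sigma=\{\tau:L\to\Qbar\mid\sigma\text{ does not occur in }\Lie A^\tau\}.\]
Each $\tau$ extends to an embedding $L_w\to\Qbar_p$ for a unique $w\mid p$, and $\DdR(V)_\tau/\Fil^0$ is the $\sigma$-eigenspace of $\Lie A^\tau$. So $\Sigma$ is the union of the sets $\Sigma(V|_{G_{L_w}})$. Each embedding of $\cK$ occurs exactly once in $\rH^1_{\rm dR}(A^\tau)$. Hence $\sigma$ does not occur in $\Lie A^{\vee\tau}=\rH^1(A^\tau,\cO_{A^\tau})$ when $\tau\notin\Sigma$.

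Let $\bT=\Hom(\cO,\Gm)$. We identify $X_*(\bT)\ot\Q=\Hom(\cO,\Q)$ with $\cK$ by the trace form. Then $\Lie\bT_{\Qbar}=\cK\ot\Qbar$ and $(V_p\bT)_\sigma=E(1)$.

Let $P\in A(L)$ and $Q\in A^\vee(L)$. The homomorphism $\alpha\mapsto\alpha Q$ defines an $\cO$-equivariant extension
\[0\to\bT\to G\to A\to0,\]
which extends to a semi-abelian scheme over $\cO_L$. For a finite place $w$, let $\nu_w:G(L_w)\to X_*(\bT)$ be the homomorphism with kernel $G(\cO_{L_w})$ extending $\ord_w$ on $\bT(L_w)$. By Hilbert's Theorem 90 and weak approximation, $P$ has a lift $\wt P\in G(L)$ with $\nu_w(\wt P)=0$ for all $w\mid p$. Let $M=[\cO\to G]$ be the $1$-motive given by $\alpha\mapsto\alpha\wt P$. Its Cartier dual \cite[\S10.2]{Del74}, with the transposed action of $\cO$, has the form $M^\vee=[\cO\to G']$, where $G'$ is an extension of $A^\vee$ by $\bT$. Let $\wt Q\in G'(L)$ be the image of $1$.

If $\cG$ is a complex semi-abelian variety with maximal torus $\mathcal T$, then $\cG(\C)$ is the direct product of its maximal compact subgroup and $\exp(X_*(\mathcal T)\ot\R)$. This defines a homomorphism
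\[\nu_\infty:\cG(\C)\to X_*(\mathcal T)\ot\R\subset\Lie\cG,\]
which is functorial in $\cG$ and equals $\log|\cdot|$ for $\Gm$.

In Deligne's symmetric description, $M$ and $M^\vee$ are given by the same bi-additive family of non-zero elements $t(\alpha,\beta)$ of the fibres $\cP(\alpha P,\beta Q)$ of the Poincar\'e bundle. Here $\wt P=(t(1,\beta))_\beta$ and $\wt Q=(t(\alpha,1))_\alpha$. Since $M$ is $\cO$-linear, $t(\alpha,1)$ corresponds to $t(1,\alpha)$ under the canonical isomorphism $\cP(\alpha P,Q)\simeq\cP(P,\alpha Q)$. In particular, translating $\wt P$ by an element of $\bT(L)$ translates $\wt Q$ by the same element. The isomorphism respects integral structures and canonical metrics, so
\begin{equation}\label{E:sym}
\nu_w(\wt Q)=\nu_w(\wt P),\qquad\nu_\infty(\tau\wt Q)=\nu_\infty(\tau\wt P).
\end{equation}
Put
\[H_\infty(P,Q)=\sum_{\tau:L\to\Qbar}\nu_\infty(\tau\wt P)-\sum_{w\nmid p}\nu_w(\wt P)\log\mathrm Nw\ \in\ \Hom(\cO,\R)=\cK\ot\R.\]
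Its value at $1\in\cO$ is the sum of the logarithms of the canonical norms of $t(1,1)$ at all places. By N\'eron's local decomposition (see \cite{MT83}), this is a non-zero multiple of the N\'eron--Tate pairing of $P$ and $Q$. Hence
\begin{equation}\label{E:NT}
H_\infty(P,\phi(P))\neq0\quad\text{if $P$ has infinite order and $\phi:A\to A^\vee$ is a polarization.}
\end{equation}

We now define the $p$-adic counterpart. Put
\[(G_\tau,R_\tau)=\begin{cases}(G^\tau,\tau\wt P)&\text{if }\tau\in\Sigma,\\ (G'^{\,\tau},\tau\wt Q)&\text{if }\tau\notin\Sigma.\end{cases}\]
In both cases $\sigma$ does not occur in the Lie algebra of the abelian quotient of $G_\tau$. Projection to the $\sigma$-eigenspace therefore gives a $\Qbar$-linear form
\[\omega_\tau:\Lie G_\tau\to\Qbar\]
which restricts to $\sigma\ot1$ on $\Lie\bT_{\Qbar}$. The point $R_\tau$ is integral at $p$, so it has a $p$-adic logarithm $\log R_\tau\in\Lie G_\tau\ot_{\Qbar}\Qbar_p$. Define
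\begin{equation}\label{E:height}
H_{p,\sigma}(P,Q)=\sum_{\tau:L\to\Qbar}\omega_\tau(\log R_\tau)-\sum_{w\nmid p}\sigma(\nu_w(\wt P))\log_p\mathrm Nw\ \in\ \Qbar_p.
\end{equation}

\subsection{Comparison with the N\'eron--Tate height}
We use the $p$-adic version of W\"ustholz's analytic subgroup theorem, proved by Matev \cite{Mat10} and by Fuchs and Pham \cite[Theorem 2.2]{FP15}.

\begin{thm}\label{T:AST}
Let $\cG$ be a commutative algebraic group over $\Qbar$ and let $\mathfrak v\subset\Lie\cG$ be a $\Qbar$-subspace. Let $R\in\cG(\Qbar)$ be a point in the domain of the $p$-adic logarithm such that $0\neq\log R\in\mathfrak v\ot_{\Qbar}\C_p$. Then $R$ lies in an algebraic subgroup $\mathcal H$ of $\cG$, defined over $\Qbar$, with $\Lie\mathcal H\subset\mathfrak v$.
\end{thm}

\begin{prop}\label{P:transfer}
If $H_{p,\sigma}(P,Q)=0$, then $\sigma(H_\infty(P,Q))=0$.
\end{prop}

\begin{proof}
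Let $S$ be the finite set of places $w$ with $\nu_w(\wt P)\neq0$. Consider
\[\cG=\prod_\tau G_\tau\times\prod_{w\in S}\Gm,\qquad R=\bigl((R_\tau)_\tau,(\mathrm Nw)_w\bigr)\in\cG(\Qbar).\]
Let $\omega$ be the $\Qbar$-linear form on $\Lie\cG$ with components $\omega_\tau$ and $-\sigma(\nu_w(\wt P))$. By the definitions and \eqref{E:sym},
\[\omega(\log R)=H_{p,\sigma}(P,Q),\qquad\omega(\nu_\infty(R))=\sigma(H_\infty(P,Q)).\]
If $\log R=0$, then $R$ is a torsion point and $\nu_\infty(R)=0$. Otherwise we apply Theorem \ref{T:AST} to $\mathfrak v=\ker\omega$. A non-zero multiple of $R$ then lies in a semi-abelian subvariety $\mathcal H^0$ with $\Lie\mathcal H^0\subset\ker\omega$. By functoriality $\nu_\infty(R)\in\Lie\mathcal H^0\ot_{\Qbar}\C$, and so $\omega(\nu_\infty(R))=0$.
\end{proof}

\subsection{Cohomological interpretation of the height}
Put $W=(V_pG)_\sigma$. It is an extension of $V$ by $E(1)$, and it is crystalline above $p$. We consider cohomology over $L$, with ramification restricted to a large finite set, or over a non-archimedean completion of $L$. In each case $\rH^0(V)=0$.

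The quotient $W[\ep]/\ep E(1)$ is the fibre product of $W$ and $V[\ep]$ over $V$. A pair $(\wt c,z)\in\rH^1(W)\times\rH^1(V[\ep])$ with a common image in $\rH^1(V)$ therefore defines a unique class in $\rH^1(W[\ep]/\ep E(1))$. Let
\[\ob(\wt c,z)\in\rH^2(E(1))\]
be the image of this class under the connecting map. Explicitly, let $c_0$ be a cocycle representing $\wt c$, and choose a $W$-valued cochain $c_1$ such that the image of $c_0+\ep c_1$ in $V[\ep]$ is a cocycle representing $z$. Then $\ob(\wt c,z)$ is represented by $dc_1+\ell\cup c_0$. In particular,
\begin{equation}\label{E:ob}
\ob(a,0)=\ell\cup a\quad\text{for }a\in\rH^1(E(1)).
\end{equation}

Let $w\mid p$. By weights, $\Dcris(W)\to\Dcris(V)$ has a unique $\varphi$-equivariant section $s$. We also write $s$ for the induced map on $\DdR$, and for the induced $G_{L_w}$-equivariant sections $\Be\ot V\to\Be\ot W$ and $\BdR\ot V\to\BdR\ot W$.

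\begin{lm}\label{L:ob}
Let $w\mid p$ and let $(\wt c,z)$ be a pair as above over $L_w$, with $\wt c=\exp(x)$. There is a unique $y\in\DdR(E(1))=L_w\ot E$ such that
\[y\equiv x-s(\delta(z))\pmod{\Fil^0\DdR(W)},\]
and we have $\ob(\wt c,z)=\ell\cup\exp(y)$.
\end{lm}

\begin{proof}
Choose $b\in\Be\ot W$ with $b-x\in\BdR^+\ot W$. Take $c_0=db$, and take $c_1$ as above. The cochain $u=c_1-\ell\cup b$ has values in $\Be\ot W$, and $du=dc_1+\ell\cup c_0$. Its image $\ol u$ in $\Be\ot V$ is a cocycle, and $\ep\ol u$ represents the image of $z$ in $\rH^1(L_w,\Be\ot V[\ep])$. Thus
\[\ol u=-\ell\cup\delta(z)+d\beta\quad\text{for some }\beta\in\BdR\ot V.\]
The cochain $u'=u-s(\ol u)$ has values in $\Be\ot E(1)$, and $du'$ represents $\ob(\wt c,z)$. Since $c_1$ has values in $W$, we have
\begin{equation}\label{E:uprime}
u'\equiv-\ell\cup\bigl(x-s(\delta(z))\bigr)-d(s\beta)\pmod{\BdR^+\ot W}.
\end{equation}
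Projecting to $V$ and using \eqref{E:Kato}, we see that the image of $x-s(\delta(z))$ lies in $\Fil^0\DdR(V)$. This gives the existence of $y$. It is unique because $\Fil^0\DdR(E(1))=0$.

The filtered module $\DdR(W)$ is isomorphic to $\DdR(E(1))\oplus\DdR(V)$. So $(\BdR/\BdR^+)\ot E(1)$ is a Galois-equivariant direct summand of $(\BdR/\BdR^+)\ot W$. By \eqref{E:uprime}, the class of $u'$ in $\rH^1(L_w,(\BdR/\BdR^+)\ot E(1))$ is $-\ell\cup y$. Applying the connecting map of \eqref{E:fund} for $E(1)$, we obtain $\ob(\wt c,z)=\ell\cup\exp(y)$.
\end{proof}

\begin{defn}
Let $\chi$ be a character of finite order. Let $c\in\rH^1(L,V\ot\chi)$ be a class whose localizations above $p$ lie in $\rH^1_f$. A deformation $z$ of $c$ is \emph{admissible} if $\delta(\loc_wz)_\tau=0$ for every $\tau\in\Sigma$, where $w$ is the place induced by $\tau$.
\end{defn}

\begin{prop}\label{P:recip}
If the Kummer class of $P$ in $\rH^1(L,V_\sigma)$ has an admissible deformation, then $H_{p,\sigma}(P,Q)=0$ for every $Q\in A^\vee(L)$.
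\end{prop}

\begin{proof}
Let $z$ be such a deformation and let $\wt c\in\rH^1(L,W)$ be the Kummer class of $\wt P$. We compute the localizations of $\ob(\wt c,z)$.

Let $w\nmid p$. By weights, $V$ and $V[\ep]$ have no cohomology over $L_w$, so $\loc_wz=0$. Write $\wt P$ as the sum of a point of $G(\cO_{L_w})$ and a point of $\bT(L_w)$. The first has trivial Kummer class, since $G(\cO_{L_w})$ has an open subgroup of pro-order prime to $p$. Let $a_w\in\rH^1(L_w,E(1))$ be the Kummer class of the second. By \eqref{E:ob},
\[\loc_w\ob(\wt c,z)=\ell\cup a_w,\qquad\ord_w(a_w)=\sigma(\nu_w(\wt P)).\]

Let $w\mid p$. A multiple of $\wt P$ lies in the formal group of $G$. By \cite[Example 3.10.1]{BK90}, $\loc_w\wt c=\exp(x)$, where $x_\tau$ is the $\sigma$-component of $\log(\tau\wt P)$. By Lemma \ref{L:ob}, $\loc_w\ob(\wt c,z)=\ell\cup a_w$ with $a_w=\exp(y)$. We claim that
\begin{equation}\label{E:claim}
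y_\tau=\omega_\tau(\log R_\tau)\quad\text{for every $\tau$ inducing $w$}.
\end{equation}

\subsubsection*{Case (i): $\tau\in\Sigma$}
Here $\DdR(W)_\tau/\Fil^0=\DdR(E(1))_\tau$, and $\delta(\loc_wz)_\tau=0$ by admissibility. So $y_\tau=x_\tau=\omega_\tau(\log\tau\wt P)$.

\subsubsection*{Case (ii): $\tau\notin\Sigma$}
Here $\Fil^0\DdR(W)_\tau=0$. Let $U=(V_pM)_\sigma$, viewed as an extension of $E$ by $W$ with class $\wt c$. The Frobenius splitting of the weight filtration gives a basis $e_0,e_1,e_2$ of $\DdR(U)_\tau$ corresponding to the graded pieces $E$, $V$ and $E(1)$, where $e_0$ lifts $1$ and $e_2$ is the standard basis of $\DdR(E(1))_\tau$. By the definition of $y$, the coefficient of $e_2$ in $x_\tau$ is $y_\tau$. By \eqref{E:fil}, the line $\Fil^0\DdR(U)_\tau$ is spanned by $e_0+x_\tau$. Its annihilator $\Fil^0\DdR(U^*(1))_\tau$ therefore contains $e_2^*-y_\tau e_0^*$.

Cartier duality identifies $U^*(1)$ with $(V_pM^\vee)_\sigma$, the extension of $E$ by $(V_pG')_\sigma$ defined by $\wt Q$. Up to signs depending only on conventions, $e_2^*$ is the $\varphi$-invariant lift of $1$ and $e_0^*$ is the standard basis of $\DdR(E(1))_\tau$. Applying \eqref{E:fil} and \cite[Example 3.10.1]{BK90} to this extension, we find that the coefficient of $e_2$ in $x_\tau$ is $\pm\omega_\tau(\log\tau\wt Q)$, with a sign independent of the choice of $\wt P$. To determine the sign, translate $\wt P$ by $\xi\ot(1+p)\in\bT(L)$ with $0\neq\xi\in X_*(\bT)$. Both the coefficient and $\omega_\tau(\log\tau\wt Q)$ increase by $\sigma(\xi)\log_p(1+p)\neq0$. So the sign is $+$, and \eqref{E:claim} is proved.

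\medskip
The sum of the local invariants of $\ob(\wt c,z)$ is zero. By local class field theory this says that $\sum_w\ell(\rec_wa_w)=0$. With the geometric normalization of the reciprocity map,
\[\ell(\rec_wa_w)=\begin{cases}\sum_{\tau\text{ inducing }w}y_\tau&\text{if }w\mid p,\\ -\ord_w(a_w)\log_p\mathrm Nw&\text{if }w\nmid p.\end{cases}\]
By \eqref{E:claim}, the sum of these numbers is $H_{p,\sigma}(P,Q)$.
\end{proof}

\subsection{Construction of admissible deformations}
Let $A$ be as in \S\ref{SS:motive}, now over the base field $F$. After replacing $F$ with $F_m$ for a large $m$, we may assume the following:
\begin{itemize}
\item[($*$)] $\cyc$ identifies $\Gamma=\Gal(F_\infty/F)$ with $1+p^m\Z_p$, where $m\geq2$; every $v\mid p$ is totally ramified in $F_\infty$; and \eqref{lev} holds for $V_\sigma|_{G_{F_v}}$, for all $\sigma$ and all $v\mid p$.
\end{itemize}
Indeed, the first two conditions hold for all large $m$. From then on the set of places above $p$ does not change, so the third involves finitely many local towers.

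\begin{thm}\label{T:deform}
Assume $(*)$ and let $V=V_\sigma$. For all but finitely many characters $\chi$ of $\Gamma$ of finite order, every class $c\in\rH^1(F,V\ot\chi)$ which is unramified outside $p$ and lies in $\rH^1_f$ above $p$ has an admissible deformation.
\end{thm}

\begin{proof}
The modules $\rH^i_\Iw(F,V)$ are finitely generated over $\cO_E[[\Gamma]][1/p]$. Let $h_1,\dots,h_q$ generate $\rH^1_\Iw(F,V)$. The cokernel of specialization at $\chi$ is the kernel of $\gamma-\chi(\gamma)^{-1}$ on $\rH^2_\Iw(F,V)$, which is zero for almost all $\chi$. For such $\chi$ we can write
\[c=\sum_ib_ih_i(\chi),\qquad b=(b_i)\in\Qbar_p^{\,q}.\]

For $v\mid p$, let $\Col_v$ and $\cS_v$ be given by Theorem \ref{T:Col}, with a common $r$. For $\tau\in\Sigma$ let $v(\tau)$ be the place it induces. Let $\cS$ be the tensor product over $\Lambda^r$ of the algebras $\cS_{v(\tau)}$, with one factor for each $\tau\in\Sigma$. Consider the matrix
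\[\cM=\bigl(\Col_{v(\tau)}(\loc_{v(\tau)}h_i)\bigr)_{\tau\in\Sigma,\,1\leq i\leq q}\]
over $\cS$, whose $\tau$-th row is placed in the $\tau$-th factor. The algebra $\cS$ is finite \'etale over $\Lambda^r$, so it becomes a finite product of fields over the fraction field of $\Lambda^r$. Over a field every matrix has a generalized inverse. Clearing denominators, we obtain a matrix $\cN$ over $\cS$ and a non-zero $g\in\Lambda^r$ with
\[\cM\cN\cM=g\cM.\]
These objects do not depend on $\chi$, and $g$ has finitely many zeros.

Put $T_0=\chi(\gamma)^{-1}-1$. Discarding finitely many more $\chi$, we may assume that $g(T_0)\neq0$ and that Theorem \ref{T:Col} applies to $\chi$ at every $v\mid p$. The points $x(\chi,\tau)$ all lie over $T_0$, so together they define a point $x$ of $\cS$. By \'etaleness, elements of $\cS$ have Taylor expansions at $x$ in $\Qbar_p[[T-T_0]]$. By Theorem \ref{T:Col}(i), $\cM b$ vanishes at $x$. Hence the vector
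\[\wt b=b-g^{-1}\cN\cM b\in\Qbar_p[[T-T_0]]^q\]
has constant term $b$, and it satisfies $\cM\wt b=0$. Let $b'$ be the coefficient of $T-T_0$ in $\wt b$, and put
\[h=\sum_i\bigl(b_i+b'_i(\gamma-\chi(\gamma)^{-1})\bigr)h_i.\]
Then $h(\chi)=c$, and $\Col_{v(\tau)}(\loc_{v(\tau)}h)$ vanishes to order at least two at $x(\chi,\tau)$ for every $\tau\in\Sigma$. By Theorem \ref{T:Col}(ii), $h(\chi_\ep)$ is an admissible deformation of $c$.
\end{proof}

\subsection{Proof of Theorem A}
We may replace $F$ with a finite extension and $A$ with an isogenous abelian variety, and we may treat the simple factors separately. CM abelian varieties have potentially good reduction everywhere \cite{ST68}. So we may assume that $A$ is as in \S\ref{SS:motive} and that $(*)$ holds.

Choose $n_0>m$ such that Theorem \ref{T:deform} applies to all $\sigma$ and all $\chi$ of order at least $p^{n_0-m}$. Let $n\geq n_0$ and $L=F_n$, and let $P\in A(L)$ be a point whose trace to $F_{n-1}$ is zero. We show that $P$ is a torsion point.

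Fix $\sigma$ and decompose the Kummer class of $P$ in $\rH^1(L,V_\sigma)$ under $\Gal(L/F)$. It is the sum of the restrictions of classes $c_\chi\in\rH^1(F,V_\sigma\ot\chi)$, where $\chi$ runs over the characters of order exactly $p^{n-m}$. Each $c_\chi$ is unramified outside $p$ and lies in $\rH^1_f$ above $p$, so it has an admissible deformation $z_\chi$. An embedding of $L$ lies in $\Sigma$ if and only if its restriction to $F$ does, and $\delta$ commutes with restriction. The sum of the restrictions of the $z_\chi$ is therefore an admissible deformation of the Kummer class of $P$.

By Proposition \ref{P:recip}, $H_{p,\sigma}(P,Q)=0$ for all $\sigma$ and all $Q\in A^\vee(L)$. By Proposition \ref{P:transfer}, $H_\infty(P,Q)=0$ for all $Q$. By \eqref{E:NT}, $P$ is a torsion point.

It follows that $A(F_\infty)\ot\Q=A(F_{n_0})\ot\Q$. The torsion subgroup of $A(F_\infty)$ is finite by a theorem of Imai \cite{Ima75}; let $t_0$ be its order. For $P\in A(F_\infty)$ and $g\in\Gal(F_\infty/F_{n_0})$, the point $gP-P$ is torsion, so $t_0P\in A(F_{n_0})$. Thus multiplication by $t_0$ maps $A(F_\infty)$, with finite kernel, into the finitely generated group $A(F_{n_0})$. This completes the proof. \qed

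\section{Applications}

\subsection{Proof of Corollary B}
After enlarging $F$, there is a non-constant morphism $f:C\to A$ over $F$, where $A$ has complex multiplication. By Theorem A, $A(F_\infty)=A(F_n)$ for some $n$. The fibres of $f$ are finite of bounded degree, so the points of $C(F_\infty)$ have bounded degree over $F_n$. The extension $F_\infty/F_n$ has finitely many subextensions of bounded degree. Hence $C(F_\infty)=C(F_{n'})$ for some $n'$, and this set is finite by Faltings' theorem \cite{Fal83}. The last assertion follows because Jacobians of Fermat curves have complex multiplication. \qed

\subsection{Proof of Corollary C}
Let $r_0$ be the corank of the Selmer group over the Iwasawa algebra. By Mazur's control theorem \cite{Maz72}, the $\Z_p$-corank of the Selmer group over the $n$-th layer is at least $r_0p^n$. Under our hypothesis this corank is the Mordell--Weil rank over that layer, which is bounded by Theorem A. Therefore $r_0=0$. \qed

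\end{document}
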